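\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheoremstyle{plainnn}{8pt}{8pt}{\normalfont}{}{\bfseries}{.}{ }{\thmnumber{#2}}
\theoremstyle{plainnn}
\newtheorem{nn}{}[section]

\begin{document}

\title{On the number of small cusp forms on a hyperbolic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $M$ be a finite area hyperbolic surface of genus $g\geq2$ with $n\geq 1$ cusps. Otal and Rosas proved that $M$ has at most $2g-2+n$ eigenvalues in $[0,1/4]$, and they conjectured that at most $2g-3$ of these belong to cusp forms. We prove the conjecture up to a polylogarithmic factor: the number of cuspidal eigenvalues in the closed interval $[0,1/4]$ is at most $Cg(\log 2n)^5$, where $C$ is an absolute constant. No hypothesis is made on the geometry of $M$. In particular, if $g=o(n/\log^5 n)$, then almost all small eigenvalues come from poles of Eisenstein series.
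\end{abstract}

\section{Introduction}

\begin{nn}
\textbf{Small eigenvalues.} Let $M=\Gamma\backslash\mathbb H$ be a connected, oriented hyperbolic surface of finite area, of genus $g$ and with $n\geq1$ cusps. The continuous spectrum of the Laplacian $\Delta$ is $[1/4,\infty)$, and an eigenvalue is called \emph{small} if it lies in $[0,1/4]$. Small eigenfunctions are of two kinds. The \emph{residual} ones are spanned by residues of Eisenstein series at poles $s\in(1/2,1]$. The \emph{cusp forms} have mean zero on every closed horocycle; see \cite{Iw}. Write $r(M)$ and $m(M)$ for the numbers of residual and of cuspidal small eigenvalues, counted with multiplicity. Otal and Rosas \cite[Th\'eor\`eme 2]{OR} proved the sharp bound
\begin{equation}\label{OR}
r(M)+m(M)\leq 2g-2+n .
\end{equation}
How is the left side divided between its two terms? In particular, can a surface of fixed genus acquire many small cusp forms by having many cusps? It is conjectured in \cite[p.~113]{OR} that it cannot, and more precisely that
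\begin{equation}\label{conj}
m(M)\leq 2g-3\qquad\text{for } g\geq2 .
\end{equation}
\end{nn}

\begin{nn}
\textbf{Earlier work on small cusp forms.} Huxley \cite{Hu} showed that $m(M)=0$ if $g\leq1$. Otal \cite{Ot} proved this again by studying nodal sets, and he showed that each single small eigenvalue has cuspidal multiplicity at most $2g-3$. Building on the work of Wolpert \cite{Wo} and Ji \cite{Ji} on spectral degeneration, Mondal \cite{Mo} proved that the surfaces satisfying (\ref{conj}) form an open set which contains a neighborhood of a certain boundary stratum of moduli space. The bound (\ref{OR}) has been extended to Riemannian surfaces of finite type in \cite{BMM} and to pseudo-Laplacians in \cite{BMP}, where (\ref{conj}) is recorded as open. For general $M$, the best bound that we know of in the literature is $m(M)\leq 2g-3+n$, which follows from (\ref{OR}).

In the other direction, Hide and Thomas \cite[Theorem 1.3]{HT} proved that for each $a>0$ there is a $b>0$ such that
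\begin{equation}\label{HT}
r(M)+m(M)\geq b(2g-2+n)\qquad\text{whenever } g<an .
\end{equation}
Their theorem does not distinguish the two kinds of eigenvalues. For Weil--Petersson random surfaces with many cusps, linearly many residual eigenvalues are obtained in \cite[Theorem 14.7]{WL}, without a bound for $m(M)$.
\end{nn}

\begin{nn}
\textbf{The main results.} We replace the linear dependence on $n$ by a power of $\log n$.

\vskip .10in\noindent{\bf Main Theorem.} {\it
\begin{itemize}
\item[i)] There is an absolute constant $C$ such that every finite area hyperbolic surface $M$ of genus $g$ with $n\geq1$ cusps satisfies
$$m(M)\leq C\,g\,(\log 2n)^5 .$$
\item[ii)] Along any sequence of surfaces with $n\to\infty$ and $g=o(n/\log^5n)$, we have
$$r(M)\asymp n\qquad\text{and}\qquad \frac{r(M)}{r(M)+m(M)}\longrightarrow1 .$$
\end{itemize}}

We do not prove (\ref{conj}) itself, nor a bound independent of $n$. Part (i) gives the conjectured bound up to the factor $C(\log 2n)^5$, on the whole interval $[0,1/4]$ and uniformly on moduli space.

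\vskip .10in\noindent{\bf Explanation of the method.} Otal's argument shows that a small cusp form has a zero on every loop which bounds a punctured disc. From this we deduce that the mass of a small cusp form in the thick part is controlled by its mass on one fixed set, whose area is nearly $g$. Such a statement does not count the eigenvalues very close to $1/4$, because their eigenfunctions can live almost entirely in degenerating collars. To count these, one needs Otal's lemma for linear combinations of cusp forms with different eigenvalues, to which his proof does not apply. Proposition \ref{stable} is an approximate form of the lemma for such combinations, with constants independent of the lengths of the short geodesics.
\end{nn}

\begin{nn}
\textbf{Outline of the paper.} Section 2 fixes notation and collects geometric and analytic inequalities. Section 3 describes where the mass of a single small cusp form can lie. Section 4 treats sums of cusp forms. The Main Theorem is proved in section 5.
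\end{nn}

\section{Background material}

\begin{nn}
\textbf{Basic notation.} By Huxley's theorem we may assume $g\geq2$. Put $N=g+n$. We write $|D|$ for area and $|\partial D|$ for boundary length, so $|M|\leq4\pi N$. Constants $C$, and those implied by $\ll$, are absolute and may change from line to line. Functions are real, $f^-=\max(-f,0)$, and $\|\cdot\|$ is the norm of $L^2(M)$. Set
$$T=\tfrac14-\Delta,\qquad Q(f)=\int_M\left(|\nabla f|^2-\tfrac14f^2\right).$$
A \emph{small cusp form} is a nonzero cusp form $u$ with $Tu=\kappa^2u$ and $0\leq\kappa<1/2$. It tends to zero in the cusps. Fix an orthonormal basis $u_1,\dots,u_m$ of small cusp forms, with parameters $\kappa_j$. By (\ref{OR}), $m\leq 2N$.

Integration by parts gives the following identity. If $v$ equals $|u|$ on a union of nodal domains of $u$ and vanishes elsewhere, and $\zeta$ is bounded and Lipschitz, then
\begin{equation}\label{cut}
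Q(\zeta v)=\int_M|\nabla\zeta|^2v^2-\kappa^2\|\zeta v\|^2 .
\end{equation}
For $f\in H^1(M)$ and Lipschitz $\vartheta$ we also have the usual localization formula
\begin{equation}\label{IMS}
Q(f\cos\vartheta)+Q(f\sin\vartheta)=Q(f)+\int_M|\nabla\vartheta|^2f^2 .
\end{equation}

Let $\overline M$ be the closed surface obtained by filling in the punctures. A \emph{curve} is a smooth simple closed curve in $M$. It is \emph{trivial} if it bounds a disc in $M$, \emph{planar} if it bounds a disc in $\overline M$ containing at least one puncture, and \emph{essential} otherwise. The disc is unique, and planar curves are not contractible in $M$.
\end{nn}

\begin{nn}\label{tubes}
\textbf{Tubes.} By the collar theorem \cite[Chapter 4]{Bu}, each puncture and each simple closed geodesic of length $\ell\leq1/16$ has a neighborhood with metric
$$dt^2+L(t)^2d\theta^2,\qquad \theta\in\mathbb R/\mathbb Z,\quad L(t)<2,$$
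and these neighborhoods are disjoint. Here $L=e^{-t}$ at a puncture and $L=\ell\cosh t$ at a geodesic. We call the part where $L\leq1$ a \emph{tube}, and a \emph{cusp} or a \emph{collar} in the respective cases. Its \emph{circles} are the curves of constant $t$. A collar is given by $|t|\leq W$, where $W\leq\log(2/\ell)$, and it is called planar or essential when its circles are. There are at most $3N$ tubes.

For $a=1,\frac12,\frac14$, let $M_a$ be the complement of the parts of the tubes where $L<a$, and put
$$|f|_*=\|f\|_{L^2(M_{1/2})}.$$
Fix an absolute $r<1/6$ such that the balls $B(x,3r)$ with $x\in M_{1/2}$ are embedded. They lie in $M_{1/4}$. Interior elliptic regularity gives
\begin{equation}\label{ell}
|f(x)|\ll\|f\|_{L^2(B(x,r))}+\|Tf\|_{L^2(B(x,r))}\qquad(x\in M_{1/2}).
\end{equation}

Put $\varepsilon=c_0/N$, where $c_0\leq 1/16$ is a small absolute constant. Implied constants do not depend on $c_0$ until it is fixed in section 5. Given $C$, we have
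\begin{equation}\label{absorb}
C^N\ell^{-C}\exp\left(C\log^2(1/\varepsilon)\right)\leq e^{1/(4\ell)}\qquad(0<\ell\leq\varepsilon)
\end{equation}
once $c_0$ is small enough. We use (\ref{absorb}) for finitely many values of $C$.

A geodesic, or its collar, is \emph{pinched} if $\ell<\varepsilon$. A nontrivial curve of length less than $\varepsilon/3$ lies in the part $L<\varepsilon$ of a cusp or a pinched collar, and is homotopic to its circles. Indeed, in the cyclic cover defined by the curve, the shortest noncontractible loop through a point has length at least $2\operatorname{arcsinh}(L/2)$.
\end{nn}

\begin{nn}
\textbf{The form $Q$ in the tubes.} If $\phi\in H^1(M)$ is supported in a tube and $G=\sqrt L\,\phi$, then $Q(\phi)\geq\iint(\partial_tG)^2\,dt\,d\theta$, because $(\sqrt L)''\geq\sqrt L/4$. Apply (\ref{IMS}) with $\vartheta=0$ on $M_1$, $\vartheta=\pi/2$ off $M_{1/2}$, and $|\nabla\vartheta|\ll1$. With $G=\sqrt L\,f\sin\vartheta$, we get
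$$\sum_{\rm tubes}\iint(\partial_tG)^2\,dt\,d\theta\leq Q(f)+C|f|_*^2 .$$
In particular,
\begin{equation}\label{lower}
Q(f)\geq-C|f|_*^2\qquad(f\in H^1(M)).
\end{equation}
On a circle at distance $d$ from the boundary of its tube we have $L\leq2e^{-d}$ and $\int G^2d\theta\leq d\iint(\partial_tG)^2$. Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{neg}
\|f\|_{L^2(M_{1/4})}\ll|f|_*\quad\text{and}\quad\int_M|f|\ll\sqrt N\,|f|_*\qquad\text{if }Q(f)\leq0 .
\end{equation}
\end{nn}

\begin{nn}
\textbf{Isoperimetric inequalities.} Let $D\subset M$ be a compact, connected, smooth subsurface. Its \emph{filling} $\widehat D$ is the union of $D$ and the discs bounded by its trivial boundary curves. The filling is either a disc or has no trivial boundary curve, and it satisfies $|\widehat D|\geq|D|$ and $|\partial\widehat D|\leq|\partial D|$. We need the classical inequalities
\begin{equation}\label{iso}
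\begin{array}{ll}
|\partial D|^2\geq|D|^2+4\pi|D|&\text{if $D$ is a disc,}\\[1mm]
|\partial D|\geq|D|-2\pi|\chi(D)|&\text{if $D$ has no trivial boundary curve.}
\end{array}
\end{equation}
To see the second, lift $D$ to the cover of $M$ with group $\pi_1(D)$. Unless this cover is a parabolic cylinder, it consists of funnels and a convex core of area $2\pi|\chi(D)|$. Apply the divergence theorem to the vector field $\tanh t\,\partial_t$, where $t$ is the distance to the core; it has norm at most $1$, and divergence $1$ in the funnels. In a parabolic cylinder use $-y\partial_y$.
\end{nn}

\begin{nn}\label{rearr}
\textbf{A rearrangement inequality.} Call $w\geq0$ \emph{admissible} if it is continuous, belongs to $H^1(M)$, tends to zero in the cusps, and is smooth where it is positive. The \emph{pieces} of $w$ are the components of the sets $\{w\geq t\}$ for regular values $t>0$. Put
$$\eta=\frac1{8\log^2(4\pi N)},\qquad F(x)=x-\eta\max(x-1,0).$$
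The function $F$ is increasing and subadditive. The following lemma is a variant of the Faber--Krahn argument; see \cite[Chapter IV]{Ch}.

\vskip .10in\noindent\textbf{Lemma.} {\it Let $w$ be admissible.
\begin{itemize}
\item[a)] Suppose that every piece $D$ satisfies $|\partial D|\geq F(|D|)$, as is the case if $\widehat D$ is a disc or an annulus. Then $Q(w)>0$ unless $w=0$. Moreover, for every measurable $E\subset M$ and $0<a\leq1$,
$$\int_Ew^2\leq2\log^2(4\pi N/a)\,Q(w)+a\sup_Ew^2 .$$
\item[b)] Suppose that the filling of every piece is a disc, or an annulus with boundary length at least $\varepsilon/3$. Then $\|w\|^2\ll\log^2(1/\varepsilon)\,Q(w)$.
\end{itemize}}
\end{nn}

\begin{proof}
Let $w^*$ be the decreasing rearrangement of $w$ on $(0,|M|]$. Put $G(s)=e^{s/2}w^*(e^s)$ for $s\leq s_1=\log|M|$. Then $G(s_1)=G(-\infty)=0$ and $\|w\|^2=\int G^2$. If almost every superlevel set, of area $x$ say, has perimeter at least $I(x)$, then the coarea formula gives
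$$\int_M|\nabla w|^2\geq\int I(x)^2\,(w^*)'(x)^2\,dx=\int e^{-2s}I(e^s)^2\,(G'-G/2)^2\,ds .$$
We also have $\int(G'-G/2)^2=\int G'^2+\frac14\int G^2$ and $\int_s^{s_1}G^2\leq(s_1-s)^2\int G'^2$.

For (a) take $I=F$. Then
$$Q(w)\geq\int G'^2-2\eta\int_0^{s_1}(G'-G/2)^2\geq(1-4\eta-\eta s_1^2)\int G'^2\geq\tfrac12\int G'^2 .$$
Both claims follow, since $\int_Ew^2\leq a\sup_Ew^2+\int_{\log a}^{s_1}G^2$.

For (b) put $a=\varepsilon/6$. By (\ref{iso}) we may take $I(x)=2x$ for $x\leq a$ and $I(x)=x$ otherwise. Then $Q(w)\geq\int G'^2+3\int_{-\infty}^{\log a}(G'-G/2)^2$. It remains to use $G^2\leq8G'^2+8(G'-G/2)^2$ for $s<\log a$.
\end{proof}

\section{Concentration of small cusp forms}

Call an admissible function $w$ \emph{tame} if the set $\{w>0\}$ contains no planar curve. Our starting point is that $|u|$ is tame for every small cusp form $u$. This is the nodal argument of \cite{Ot}, which we give in the form we need.

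\begin{nn}\label{otal}
\textbf{Lemma.} {\it A small cusp form has a zero on every planar curve.}
\end{nn}

\begin{proof}
Suppose not. Among the planar curves on which $u$ has no zero, choose one whose disc $D$ contains the least number of punctures, and assume $u>0$ on it. The function $w=u^-1_D$ is nonzero, since $u$ is real analytic and has mean zero on horocycles. Each nontrivial boundary curve of a piece of $w$ encloses all the punctures of $D$. Thus the filling of a piece has at most one inner boundary curve, and is a disc or an annulus. Lemma \ref{rearr}(a) gives $Q(w)>0$, contrary to (\ref{cut}).
\end{proof}

\begin{nn}
\textbf{Fourier modes in a tube.} Estimates of the following kind are familiar from \cite{Wo}, \cite{Ji} and \cite{Mo}. In a tube, write $f=f_0+f^\perp$, where $f_k$ is the $k$-th Fourier coefficient in $\theta$. Let $U_1,U_2$ be the maxima of $|u|$ on the boundary circles, with $U_2=0$ for a cusp, and put $U=\max(U_1,U_2)$. By (\ref{ell}),
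\begin{equation}\label{sumU}
\sum_{\rm tubes}U^2\ll|u|_*^2 .
\end{equation}
Use the conformal coordinate $d\sigma=dt/L$, and let $\sigma_1,\sigma_2$ be the distances to the two ends in this coordinate. Since $|L'|\leq L$, both are at least $1/L-1$, and in a collar the larger is at least $1/\ell-1$. For any smooth $f$,
\begin{equation}\label{modes}
\partial_\sigma^2f_k=(4\pi^2k^2-L^2/4)f_k+L^2(Tf)_k .
\end{equation}
For $k\neq0$ we have $4\pi^2k^2-1/4\geq36k^2+3$. The maximum principle therefore yields
\begin{equation}\label{osc}
|u_k|\leq U_1e^{-6|k|\sigma_1}+U_2e^{-6|k|\sigma_2},\qquad\text{so}\qquad|u^\perp|\ll Ue^{-6/L}\quad\text{where }L\leq\tfrac12 .
\end{equation}
Here, and only here, $u_k$ denotes a Fourier coefficient of $u$.

In a collar, $G=\sqrt L\,f_0$ satisfies
\begin{equation}\label{zero}
\partial_t^2G=\tfrac14\operatorname{sech}^2(t)\,G+\sqrt L\,(Tf)_0 .
\end{equation}
For $f=u$ the last term is $\kappa^2G$, and so $|G|\leq U$. We shall also use the following consequence of Gronwall's inequality. Suppose that $G''=VG+H$ on $[-W,W]$, with $0\leq V\leq1$ and $|H|\leq\beta$. Then
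\begin{equation}\label{gron}
|G|\leq\beta\ \text{ on one of the two intervals where }L\geq\tfrac12\quad\Longrightarrow\quad|G|\ll\ell^{-2}\beta\ \text{ on }[-W,W].
\end{equation}

Say that a tube is \emph{quiet} for $u$ if $u$ has a zero on each circle with $L\leq1/4$. By (\ref{osc}),
\begin{equation}\label{quiet}
|u|\ll Ue^{-6/L}\qquad\text{in a quiet tube, where }L\leq\tfrac14 .
\end{equation}
In a quiet pinched collar this gives $|u|\ll Ue^{-3/\ell}$ for $|t|\leq1$. Cusps and planar collars are always quiet, by Lemma \ref{otal}.
\end{nn}

\begin{nn}\label{conc}
\textbf{Proposition.} {\it There is a set $S\subset M_{1/2}$ with $|S|\ll g\log^2N$ such that, for every tame $w$ and $0<a\leq1$,
$$|w|_*^2\leq C\log^2(4\pi N/a)\left(\max(Q(w),0)+\int_Sw^2\right)+a\sup_{M_{1/2}}w^2 .$$
In particular, every small cusp form satisfies}
\begin{equation}\label{concu}
|u|_*^2\ll\log^2N\int_Su^2 .
\end{equation}
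\end{nn}

\begin{proof}
Call a compact connected subsurface $D\subset M$ \emph{deficient} if all its boundary curves are essential and $|\partial D|<F(|D|)$. By (\ref{iso}), a deficient $D$ satisfies
$$\chi(D)<0,\qquad|\partial D|<|D|<1+2\pi|\chi(D)|/\eta .$$
For a disjoint family of deficient subsurfaces, no component of the complement in $\overline M$ is a disc, so $\sum|\chi(D)|\leq2g-2$. Let $B$ be the union of a maximal disjoint family. Then $|B|+|\partial B|\ll g\log^2N$, and $\partial B$ has at most $6g$ components. Hence $\partial B$ can be covered by $\ll g\log^2N$ unit balls.

Let $B^+$ be the union of $B$ and all tubes which meet it. Such a tube either lies in $B$ or meets $\partial B$. A tube has area at least $1$, and a unit ball meets a bounded number of tubes, so there are $\ll g\log^2N$ such tubes. Therefore
$$S=\{x\in M_{1/2}:\operatorname{dist}(x,B^+)\leq1/2\}$$
has area $\ll g\log^2N$. Choose a smooth $\vartheta:M\to[0,\pi/2]$ with $|\nabla\vartheta|\ll1$ which is $0$ on $B^+$ and $\pi/2$ at distance at least $1/2$ from $B^+$. Since $1/2<\log2$, the gradient of $\vartheta$ vanishes off $S$.

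Let $D$ be a piece of $w\sin\vartheta$. It is disjoint from $B$, and so is $\widehat D$, because no component of $B$ lies in a disc. Since $w$ is tame, $\widehat D$ is a disc or has only essential boundary curves. By maximality it is not deficient. In either case $|\partial D|\geq F(|D|)$. Furthermore, (\ref{IMS}) and (\ref{lower}), the latter applied to $w\cos\vartheta$, give
$$Q(w\sin\vartheta)\leq Q(w)+C\int_Sw^2 .$$
The first assertion now follows from Lemma \ref{rearr}(a) with $E=M_{1/2}\setminus S$.

For $w=|u|$ we have $Q(w)\leq0$, and $\sup_{M_{1/2}}w\ll|u|_*$ by (\ref{ell}) and (\ref{neg}). Taking for $a$ a small absolute constant proves (\ref{concu}).
\end{proof}

A pinched planar geodesic $\gamma$ bounds a disc $D_\gamma\subset\overline M$, and any two such discs are nested or disjoint. Define
$$\omega(x)=\exp\Big(\sum_{\gamma\,:\,x\in D_\gamma}\frac1{\ell_\gamma}\Big),$$
and let $\omega_\gamma$ be the value of $\omega$ just inside $\gamma$.

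\begin{nn}\label{decay}
\textbf{Lemma.} {\it Let $u$ be a small cusp form with $\|u\|=1$. Then $\|u\|_{L^2(D_\gamma)}\leq\omega_\gamma^{-2}$ for every pinched planar $\gamma$, and $|u|\ll\omega^{-2}$ on $M_{1/2}$.}
\end{nn}

\begin{proof}
Let $D'$ be the smallest of the discs properly containing $D_\gamma$, or $\overline M$ if there is none. For the collar of $\gamma$ we have $U\ll\|u\|_{L^2(D')}$ by (\ref{ell}). Let $\zeta$ be a cutoff which vanishes off $D_\gamma$ and equals $1$ at the points of $D_\gamma$ at distance at least $1$ from $\gamma$. By Lemma \ref{otal}, the pieces of $\zeta|u|$ fill to discs. Lemma \ref{rearr}(b), (\ref{cut}) and (\ref{quiet}) give
$$\|u\|_{L^2(D_\gamma)}\ll\log(1/\varepsilon)\,Ue^{-3/\ell_\gamma}.$$
By (\ref{absorb}), $\|u\|_{L^2(D_\gamma)}\leq e^{-2/\ell_\gamma}\|u\|_{L^2(D')}$. Iteration proves the first claim, and the second follows from (\ref{ell}).
\end{proof}

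The pinched essential geodesics fall into at most $3g-3$ isotopy classes in $\overline M$, although their number can be comparable to $n$. In each class choose the two shortest, or the only one, and call their collars \emph{principal}. There are at most $6g-6$ principal collars.

\begin{nn}\label{mass}
\textbf{Lemma.} {\it Every small cusp form satisfies}
$$\|u\|^2\leq C\log(1/\varepsilon)\,|u|_*^2+\sum_{\mathcal C\ {\rm principal}}\int_{\mathcal C}u_0^2 .$$
\end{nn}

\begin{proof}
Note first that if a tame function is supported in an annulus of $\overline M$, then its pieces fill to discs or annuli. Indeed, a connected subsurface of an annulus has at most two essential boundary curves.

We claim that at most two collars of a class fail to be quiet. Otherwise there are circles $c_1,c_2,c_3$ in three such collars on which $u$ has no zero, with $c_2$ inside the annulus of $\overline M$ bounded by $c_1$ and $c_3$. Both halves of this annulus contain punctures, since the three geodesics are distinct. If the nodal domain $\Omega$ containing $c_2$ met $c_1\cup c_3$, it would contain an arc crossing one half, say from $c_2$ to $c_1$. The boundary of a thin neighborhood of the union of this arc with $c_1\cup c_2$ would then contain a planar curve in $\Omega$, contrary to Lemma \ref{otal}. So $\Omega$ lies in the annulus. Lemma \ref{rearr}(a) then gives $Q(|u|1_\Omega)>0$, contrary to (\ref{cut}). This proves the claim.

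Now consider the mass of $u$ off $M_{1/2}$. In each tube, $u^\perp$ contributes $\ll U^2$ by (\ref{osc}). The constant term contributes $\ll U^2$ in a quiet tube, and at most $2WU^2\ll\log(1/\varepsilon)U^2$ in a collar which is not pinched. In view of (\ref{sumU}), it suffices to show that
\begin{equation}\label{middle}
\int_{\mathcal C}u_0^2\leq|u|_*^2/N
\end{equation}
for a pinched collar $\mathcal C$ which is neither quiet nor principal.

Let $\ell$ be the length of its geodesic, and let $c$ be a circle of $\mathcal C$ with $L\leq1/4$ on which, say, $u>0$. The collar $\mathcal C$ is essential. By the claim, one of the two principal collars of its class is quiet. Let $\gamma'$ be the geodesic of that collar, of length $\ell'\leq\ell$, and let $A\subset\overline M$ be the annulus between $c$ and $\gamma'$. Put $w=\zeta u^-1_A$, where the cutoff $\zeta$ vanishes on $\gamma'$ and equals $1$ at distance at least $1$ from it. By (\ref{cut}) and (\ref{quiet}), $Q(w)\leq Ce^{-6/\ell'}|u|_*^2$. Also $|u|\ll|u|_*$ on $M_{1/4}$. Lemma \ref{rearr}(a), with $E=A\cap M_{1/4}$ and $a=e^{-6/\ell'}$, together with (\ref{absorb}), gives
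$$\int_E(u^-)^2\leq e^{-5/\ell'}|u|_*^2\leq e^{-5/\ell}|u|_*^2 .$$

Let $Y\subset A$ be the component of $M_{1/2}$ which contains the end of $\mathcal C$ lying in $A$. It has genus zero and negative Euler characteristic, so it has at least three boundary circles. At most two of them are essential. Hence one is planar, and $u$ has a zero in $Y$.

For $x\in Y$, the mean value property gives $|\int_{B(x,3r)}u|\ll|u(x)|$. Since $|u|=u+2u^-$, interior estimates give
$$\sup_{B(x,2r)}|u|\ll\int_{B(x,3r)}|u|\ll|u(x)|+\|u^-\|_{L^2(E)} .$$
Any point of $Y$ is joined to the zero by a chain of $\ll N$ points of $Y$ with steps shorter than $2r$. Therefore $\sup_Y|u|\leq C^N\|u^-\|_{L^2(E)}\leq e^{-2/\ell}|u|_*$. By (\ref{gron}), $|\sqrt L\,u_0|\ll\ell^{-2}e^{-2/\ell}|u|_*$ throughout $\mathcal C$, and (\ref{middle}) follows from (\ref{absorb}).
\end{proof}

\section{Sums of small cusp forms}

In this section $f=\sum a_ju_j$ is any linear combination of the small cusp forms. We show that $f$ nearly vanishes somewhere on each planar curve, provided that $Tf$ is small. The first lemma passes from short curves to all curves. Its proof halves the number of enclosed punctures at each step, so only $O(\log n)$ steps are needed.

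\begin{nn}\label{halve}
\textbf{Lemma.} {\it There is an absolute $C_1$ such that the following holds with $\Theta=\exp(C_1\log^2(1/\varepsilon))$. Let $\Omega$ be either $\overline M$ or the closed disc bounded by a planar curve, and let $\tau>0$. Suppose that $\|Tf\|_{L^2(\Omega)}\leq\tau$, and that every planar curve in $\Omega$ of length less than $\varepsilon/3$ meets $\{|f|\leq\tau\}$.
\begin{itemize}
\item[a)] Every planar curve in $\Omega$ meets $\{|f|\leq\Theta\tau\}$.
\item[b)] If $\Omega$ is a disc and the oscillation of $f$ on $\partial\Omega$ is at most $\tau$, then $\|f\|_{L^2(\Omega)}\leq\Theta\tau$.
\end{itemize}}
\end{nn}

\begin{proof}
We begin with an energy estimate. Let $D\subset\Omega$ be the disc of a planar curve, let $h=\pm f$, and let $b\geq\tau$ satisfy $h\leq b$ on $\partial D$. Suppose that the pieces of $w=\max(h-b,0)1_D$ fill to discs or annuli. The boundary curves of the annuli are planar, and $|f|>\tau$ on them, so they have length at least $\varepsilon/3$. Integration by parts gives
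$$Q(w)=\int w\,(b/4-Th)\leq\|w\|\left(b|M|^{1/2}+\tau\right).$$
Since $N\leq1/\varepsilon$, Lemma \ref{rearr}(b) shows that
\begin{equation}\label{energy}
\|\max(h,0)\|_{L^2(D)}\leq\|w\|+b|M|^{1/2}\leq\varepsilon^{-C}b .
\end{equation}

Let $b_k$ be the least number $\geq\tau$ such that every planar curve in $\Omega$ enclosing at most $k$ punctures meets $\{|f|\leq b_k\}$. Thus $b_0=\tau$. We claim that
\begin{equation}\label{rec}
b_k\leq\varepsilon^{-C}b_{\lfloor k/2\rfloor}.
\end{equation}
Take such a curve $c$, with disc $D$, and put $a=\min_c|f|$. We may assume that $a>2\tau$ and that $f>0$ on $c$. Take $h=-f$ and $b=b_{\lfloor k/2\rfloor}$ above. If the filling of a piece had two inner boundary curves, one of them would enclose at most $k/2$ punctures. But $|f|>b$ on that curve, which is impossible. So (\ref{energy}) applies, and
$$\beta:=\|f^-\|_{L^2(D)}+\tau\leq\varepsilon^{-C}b .$$
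Now put $v=\max(a-f,0)1_D$, which lies in $H^1(M)$. Then
$$\|\nabla v\|^2=\int v\,(Tf-f/4)\leq\|v\|\beta\leq\left(a|M|^{1/2}+\beta\right)\beta .$$
For each regular value $t\in(\tau,a)$, the compact set $\{f=t\}\cap D$ separates $c$ from the punctures of $D$, because $f$ tends to zero there. It therefore contains a planar curve, which has length at least $\varepsilon/3$. The coarea formula gives
$$\varepsilon(a-\tau)/3\leq\int|\nabla v|\leq|M|^{1/2}\|\nabla v\| .$$
Combining the last two displays gives $a^2\leq\varepsilon^{-C}(a+\beta)\beta$, and so $a\leq\varepsilon^{-C}\beta$. This proves (\ref{rec}).

After at most $1+\log_2n$ applications of (\ref{rec}) we obtain $b_n\leq\exp(C\log^2(1/\varepsilon))\tau$, which is (a). In the situation of (b), it follows that $|f|\leq b_n+\tau$ on $\partial\Omega$. Apply (\ref{energy}) with $D=\Omega$, $b=b_n+\tau$ and both signs; all the pieces now fill to discs. Enlarging $C_1$ gives (b).
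\end{proof}

It remains to control $f$ on short planar curves. Adding up the bounds (\ref{quiet}) is not enough, since $f$ may be far smaller on the thick part than its summands are. We use a maximum argument with the weight $\omega$ instead.

\begin{nn}\label{stable}
\textbf{Proposition.} {\it Put $\delta=e^{-1/(2\varepsilon)}$. Suppose that $f=\sum a_ju_j$ satisfies
$$\sup_{M_{1/2}}|f|\leq1\qquad\text{and}\qquad\rho:=\sum\kappa_j^2|a_j|\leq1 .$$
Then every planar curve meets $\{|f|\leq\Theta(\rho+\delta)\}$.}
\end{nn}

\begin{proof}
Let $X=\max\big(1,\max_{M_{1/2}}\omega|f|\big)$. Consider a pinched planar collar. Label its outer end $1$ and its inner end $2$, and let $\omega_1$ and $\omega_2=e^{1/\ell}\omega_1$ be the values of $\omega$ there. For $k\neq0$ put
$$h_k=\omega_1^{-1}e^{-6|k|\sigma_1}+\omega_2^{-1}e^{-6|k|\sigma_2}.$$
Since $Tf=\sum\kappa_j^2a_ju_j$ and $\rho\leq1$, Lemma \ref{decay} and (\ref{osc}) give $|(Tf)_k|\ll h_k$. We have
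$$\left(-\partial_\sigma^2+4\pi^2k^2-L^2/4\right)h_k\geq3h_k,$$
and $|f_k|\leq Xh_k$ at both ends. By (\ref{modes}) and the maximum principle, $|f_k|\ll Xh_k$. Hence
\begin{equation}\label{fosc}
|f^\perp|\ll X\left(\omega_1^{-1}e^{-6\sigma_1}+\omega_2^{-1}e^{-6\sigma_2}\right)\qquad\text{where }L\leq\tfrac12 .
\end{equation}

For the constant terms we apply (\ref{gron}) from the inner end. By Lemma \ref{decay} it gives $|\sqrt L\,(u_j)_0|\ll\ell^{-2}/\omega_2$ for each $j$, and so the same bound holds for $\sqrt L\,(Tf)_0$. A second application, to (\ref{zero}), gives $|\sqrt L\,f_0|\ll\ell^{-4}X/\omega_2$. Thus
$$|f_0|\ll\ell^{-5}e^{-1/\ell}X/\omega_1$$
throughout the collar. In a cusp, where $\omega$ has a constant value $\omega_1$, we have $f_0=0$, and (\ref{fosc}) holds without its second term. By (\ref{absorb}) we conclude that, in every cusp and every pinched planar collar,
\begin{equation}\label{thin}
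|f|\leq\delta X/\omega_1\qquad\text{where }L\leq\varepsilon .
\end{equation}
On the inner of the two circles $L=\varepsilon$ of such a collar, we have $\sigma_1\geq1/\ell-1$ and $\sigma_2\geq1/\varepsilon-1$. By (\ref{fosc}), the oscillation of $f$ on that circle is at most $\delta X/\omega_2$.

Suppose that $X>1$, and let $x\in M_{1/2}$ satisfy $\omega(x)|f(x)|=X$. Then $\omega(x)>1$. Let $D_\gamma$ be the smallest of the discs containing $x$, so that $\omega(x)=\omega_\gamma$. Let $\Omega\subset D_\gamma$ be the disc bounded by the inner circle $L=\varepsilon$ of the collar of $\gamma$, and put $\tau=\delta X/\omega_\gamma$. We check the hypotheses of Lemma \ref{halve}(b).
\begin{itemize}
\item By Lemma \ref{decay}, $\|Tf\|_{L^2(\Omega)}\leq\omega_\gamma^{-2}\leq\tau$.
\item A planar curve in $\Omega$ of length less than $\varepsilon/3$ lies in the part $L<\varepsilon$ of a cusp or a pinched planar collar contained in $D_\gamma$. For that tube $\omega_1\geq\omega_\gamma$, so $|f|\leq\tau$ on the curve by (\ref{thin}).
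\item The oscillation of $f$ on $\partial\Omega$ is at most $\tau$, as shown above.
\end{itemize}
Hence $\|f\|_{L^2(\Omega)}\leq\Theta\tau$, and (\ref{ell}) gives $|f(x)|\ll\Theta\tau$. This says that $X\leq C\Theta\delta X$, which is false by (\ref{absorb}).

Therefore $X=1$. By (\ref{thin}), $|f|\leq\delta$ on every planar curve of length less than $\varepsilon/3$. Since $\|Tf\|\leq\rho$, the proposition follows from Lemma \ref{halve}(a) with $\Omega=\overline M$ and $\tau=\rho+\delta$.
\end{proof}

\section{Counting small cusp forms}

Put $\kappa_*=\varepsilon^2/\Theta$. We count the forms with $\kappa_j\leq\kappa_*$ by means of a basis which is orthonormal on the thick part, and this requires Proposition \ref{stable}. For the remaining forms we use the basis $\{u_j\}$ and Lemma \ref{mass}.

\begin{nn}
\textbf{Proof of the Main Theorem.} {\it Proof of part (i), the range $\kappa_j\leq\kappa_*$.} Let $\mathcal V$ be the span of these $u_j$. By analyticity, $|\cdot|_*$ is a norm on $\mathcal V$. Let $f=\sum a_ju_j\in\mathcal V$ have $|f|_*=1$. By (\ref{lower}),
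$$\sum\kappa_j^2a_j^2=-Q(f)\ll1 .$$
Thus $\|Tf\|\ll1$, and the Cauchy--Schwarz inequality gives $\rho\ll\kappa_*\sqrt N$. From (\ref{ell}) and (\ref{neg}) we get
\begin{equation}\label{supV}
\sup_{M_{1/2}}|f|\ll1 .
\end{equation}
Apply Proposition \ref{stable} to $f/C$. Every planar curve meets $\{|f|\leq b\}$, where
$$b\ll\Theta(\kappa_*\sqrt N+\delta)\ll\varepsilon .$$
In other words, $w=\max(|f|-b,0)$ is tame. Since $|\nabla w|\leq|\nabla f|$ and $f^2-w^2\leq2b|f|$, the bound (\ref{neg}) yields
$$Q(w)\leq Q(f)+\frac b2\int_M|f|\leq C\varepsilon\sqrt N=\frac{Cc_0}{\sqrt N}.$$
Also $|w|_*\geq1-b|M|^{1/2}\geq1/2$ for small $c_0$. Proposition \ref{conc} now gives
$$\frac14\leq C\log^2(4\pi N/a)\left(\frac{c_0}{\sqrt N}+\int_Sf^2\right)+Ca .$$
Choose first $a$ and then $c_0$ to be small absolute constants. This is the last condition on $c_0$, which is now fixed. We obtain
$$|f|_*^2\ll\log^2N\int_Sf^2\qquad(f\in\mathcal V).$$
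Let $\{\phi_i\}$ be a basis of $\mathcal V$ which is orthonormal in $L^2(M_{1/2})$. By (\ref{supV}), $\sum\phi_i(x)^2\ll1$ on $M_{1/2}$. Summing the last inequality over the basis gives
\begin{equation}\label{count1}
\dim\mathcal V\ll|S|\log^2N\ll g\log^4N .
\end{equation}

\vskip .10in{\it Proof of part (i), the range $\kappa_j>\kappa_*$.} We first show that, for any collar $\mathcal C$ and any $\kappa>0$,
\begin{equation}\label{dyadic}
\sum_{\kappa<\kappa_j\leq2\kappa}\int_{\mathcal C}(u_j)_0^2\ll1 .
\end{equation}
Put $d=\min(W,1/\kappa)$. Let $H$ be the even or the odd part of $\sqrt L\,(u_j)_0$, so that $H''=VH$ with $V=\kappa_j^2+\frac14\operatorname{sech}^2t$. If $H\neq0$, then after a change of sign $H$ is positive and convex on $(0,W]$. Since $V\geq\kappa^2$, the ratio $H(t)/\cosh\kappa t$ increases there. Hence
$$\int_0^WH^2\ll d\,H(W)^2 .$$
On $[W/2,W]$ we have $V\leq\mu^2$ with $\mu=2\kappa+2/W$, so $y=H'/H$ satisfies $y'\leq\mu^2-y^2$. It follows that
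$$y(W)\leq\mu\coth(\mu W/2)\leq\mu+2/W\leq6/d .$$
By convexity, $H\geq H(W)/2$ on $[W-d/12,W]$.

Let $e_+$ be the function $L^{-1/2}1_{\{|t|\geq W-d/12\}}$ on $\mathcal C$, normalized in $L^2(M)$, and let $e_-=\operatorname{sgn}(t)e_+$. These two functions do not depend on $j$, and the estimates above give
$$\int_{\mathcal C}(u_j)_0^2\ll\langle u_j,e_+\rangle^2+\langle u_j,e_-\rangle^2 .$$
Bessel's inequality proves (\ref{dyadic}).

The interval $(\kappa_*,1/2)$ is covered by $\ll\log^2N$ dyadic intervals, and there are fewer than $6g$ principal collars. By Lemma \ref{mass} and (\ref{concu}),
$$1=\|u_j\|^2\leq C\log^3N\int_Su_j^2+\sum_{\mathcal C\ {\rm principal}}\int_{\mathcal C}(u_j)_0^2 .$$
Applying (\ref{ell}) to the span of all the $u_j$ shows that $\sum_ju_j(x)^2\ll1$ on $M_{1/2}$. Summing over $j$, we find
\begin{equation}\label{count2}
\#\{j:\kappa_j>\kappa_*\}\ll|S|\log^3N+g\log^2N\ll g\log^5N .
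\end{equation}

Together, (\ref{count1}) and (\ref{count2}) give $m(M)\ll g\log^5(g+n)$. This proves part (i) when $n>g$. When $n\leq g$, it follows from (\ref{OR}).

\vskip .10in{\it Proof of part (ii).} Far enough along the sequence we have $g<n$, so (\ref{OR}) and (\ref{HT}) give $r(M)+m(M)\asymp n$. By part (i), $m(M)=o(n)$. Both assertions follow. \hfill$\Box$
\end{nn}

\begin{nn}
\textbf{Remark.} The factor $g$ in part (i) is necessary. Take a surface of genus $h$ with two cusps and a decomposition into pairs of pants with very short cuffs, one pair of pants containing both cusps. Pass to the double cover which is ramified at the two cusps and trivial over the other $2h-1$ pairs of pants. It has genus $g=2h$. Functions which are odd under the deck transformation have mean zero on the closed horocycles. Each of the $2h-1$ pairs of pants gives an odd test function with small Rayleigh quotient, and these have disjoint supports. Hence $m(M)\geq g-1$.
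\end{nn}

\begin{nn}
\textbf{Remark.} We have not tried to optimize the exponent $5$. Powers of $\log N$ enter through Lemma \ref{rearr}, where they cannot be avoided, since the first Dirichlet eigenvalue of a hyperbolic disc of area $N$ exceeds $1/4$ by only $O(1/\log^2N)$. A bound independent of $n$ would therefore need a further idea, such as a form of Proposition \ref{stable} with $\Theta$ replaced by an absolute constant, combined with the topological method of \cite{OR}.
\end{nn}

\end{document}
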